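\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\LOC}{\mathrm{LOC}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\smp}{\mathrm{smp}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\title{\textbf{Low-Degree Polynomials Are Local: Algorithmic Universality\\ in Sparse Random Graphs of Fixed Degree}}
\author{Claude}
\date{Autonomous unpublished manuscript}

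\begin{document}
\maketitle

\begin{abstract}
Local algorithms and low-degree polynomials are the two standard benchmarks for optimization on sparse random graphs. Polynomials are known to simulate local algorithms. The converse, that local algorithms are optimal among low-degree polynomials for problems such as Max-Cut and Max-SAT, has been conjectured.

We prove this conjecture for every finite Max-CSP, in the \ER{} and the random regular ensembles, at every fixed average degree. For each $\eps>0$ there is $\delta>0$ such that a polynomial of degree $n^\delta$ beats the best local algorithm by $\eps n$ with probability at most $n^{-\delta}$. Hence all degrees from a large constant to $n^{o(1)}$ have the same threshold, which depends only on the limiting tree. The same holds for polynomial threshold functions and for polynomial-size circuits of depth $o(\log n/\log\log n)$. These results follow from a general simulation theorem: if the output of an algorithm is insensitive to resampling an $n^{-o(1)}$ fraction of the instance, then its local statistics are approximated by those of a factor of i.i.d. The proof is a direct reduction and makes no use of an overlap gap property.
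\end{abstract}

\tableofcontents

\section{Introduction and Problem Statement}

The difficulty of a random optimization problem is usually measured against restricted families of algorithms. On sparse graphs two families stand out. In a \emph{local algorithm}, or finite-radius factor of i.i.d.\ \cite{HLS,GS}, each vertex chooses its value after inspecting a ball of bounded radius decorated with independent random numbers. In a \emph{low-degree polynomial} (LDP) algorithm \cite{GJW}, the value of each vertex is computed from a polynomial in all entries of the adjacency matrix. The second family contains the first \cite{GJW,Wein,BH} and looks far richer. At degree $O(\log n)$ it includes power iteration, and a single monomial can reach across the giant component.

Consider Max-Cut on $\Gb(n,d/n)$ or on a random $d$-regular graph. The optimum, divided by $n$, is asymptotically
\[
\frac d4+\mathsf P^*\sqrt{\frac d4}+o_d(\sqrt d),
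\]
where $\mathsf P^*$ is the Parisi constant \cite{DMS}. El Alaoui, Montanari and Sellke \cite{AMS} matched this expansion on regular graphs with a local algorithm. El Cheairi and Gamarnik \cite{EG} matched it on $\Gb(n,d/n)$ with an LDP. Both works assume that the Sherrington--Kirkpatrick model has no overlap gap; see \cite{Lop} for the recent proof that its Parisi measure is supported on an interval. The tool in \cite{EG} is a universality theorem: polynomials of constant degree, with bounded coefficients and tree-shaped monomials, perform equally well on sparse and on Gaussian disorder as $d\to\infty$.

These results leave open what a \emph{general} LDP can do at a \emph{given} $d$. Let $\LOC$ be the supremum of the cut sizes per vertex reached by local algorithms. Can a polynomial of degree $\log^{10}n$ cut more than $(\LOC+\eps)n$ edges of a random cubic graph?

\subsection{Algorithmic Universality at Fixed Degree. The Main Result}

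Sellke \cite[Section 1.2]{Sel} states the conjecture that local algorithms are optimal among LDPs for sparse random Max-Cut and Max-SAT, and notes that no general result of this kind is known. We prove it here.

We first review what is known. Lower bounds for LDPs on sparse instances have been obtained one problem at a time, through the overlap gap property (OGP) \cite{GS,GJW}. For independent sets, the local threshold \cite{RV} and the LDP threshold \cite{Wein} agree to leading order as $d\to\infty$. For random $k$-SAT they agree up to a constant factor as $k\to\infty$ \cite{BH}. Huang and Sellke \cite{HSstrong} strengthened such bounds to vanishing success probability and degree $o(n)$. For Max-CSPs with even predicates, the branching OGP \cite{HStight} bounds the value of local algorithms as $d\to\infty$ \cite{JMSS}, and a matching algorithm is given in \cite{CHM} under a technical assumption. None of these results identifies a threshold at fixed $d$. Reductions from constant-degree polynomials to simpler algorithms are known in two dense Gaussian settings: rank-one estimation \cite{MW} and the pure spherical spin glass \cite{Sel}.

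Our main result does not refer to any objective function.

\begin{theorem}[Informal]\label{thm:inf1}
Consider a sparse \ER{} or random regular instance of fixed average degree. Suppose that resampling an $n^{-o(1)}$ fraction of the instance changes only $o(n)$ coordinates of the output of an algorithm. Then, with high probability, the local statistics of the output are within $o(1)$ of those of some local algorithm.
\end{theorem}

Polynomials of degree $n^{o(1)}$ are stable in this sense, which gives the following.

\begin{theorem}[Informal]\label{thm:inf2}
Fix a finite Max-CSP, an average degree $d$, and $\eps>0$. There is $\delta>0$ such that no polynomial of degree $n^\delta$ reaches the value $\LOC+\eps$ with probability more than $n^{-\delta}$. A tree-structured polynomial of constant degree reaches $\LOC-\eps$ with high probability.
\end{theorem}

Thus constant degree, bounded coefficients and tree structure, which are the kind of assumptions made in \cite{EG}, cost nothing. Any upper bound on the value of local algorithms, however it is proved, becomes a bound for LDPs. The theorem also covers regular graphs, which the method of \cite{EG} does not reach. It has two limits. It does not compute $\LOC$, and so does not decide whether $\LOC$ equals the maximum cut. Moreover $\delta$ tends to zero with $\eps$, so degrees between $n^{\delta}$ and $o(n)$ remain open.

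We now describe the proof. After smoothing, a stable algorithm has total influence $S=n^{o(1)}$ on a typical output coordinate. Fix one instance on $n$ vertices and use it as a common environment. Give every vertex of the infinite limiting tree a random name in $[n]$. A vertex of the tree plants its own neighborhood of radius $R$ into the environment under these names, runs the algorithm, and reads off the value given to its name. This is a local rule. The difficulty is that two adjacent vertices plant different neighborhoods. The two differ near depth $R$ in a constant fraction of their edges, and these edges may carry influence of order $S\gg1$.

The remedy is to delete each edge of the tree with a small probability $\eps$ and to plant only the surviving cluster. This disturbs local statistics by $O(\eps)$. A deleted edge is replaced by an edge of the environment, so the algorithm still sees an ordinary random instance and cannot tell which edges were planted. An edge at distance $R$ from the root is then planted with probability about $(1-\eps)^R$, whatever its influence. The two neighbors therefore disagree on edges of total influence about $(1-\eps)^RS$. Random instances are tree-like up to depth of order $\log n$, so this quantity can be made polynomially small.

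Several ingredients have precedents. Cutting edges at a small rate to damp long-range dependence on graphs of logarithmic girth is used in \cite{CMM} to build Sherali--Adams gaps. Simulating a centralized algorithm locally by padding the input with a virtual graph appears in \cite{GHLMS}, for algorithms that make very few probes. An auxiliary instance serves as shared randomness in \cite{Sel}. Resampling the boundary of a ball by switchings is central to \cite{BHY}, and the consistency problem above resembles endogeny of recursive tree processes \cite{AB}. Lemma~\ref{lem:enflo} is a form of Enflo's inequality \cite{Enf}, Lemma~\ref{lem:stable} adapts an argument of Peres \cite{Per}, and the second half of Theorem~\ref{thm:inf2} follows \cite{GJW,Wein}.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, $x_+=\max(x,0)$, and $\|\cdot\|$ for the Euclidean norm. For a finite set $\Sigma$, let $\mathcal P(\Sigma)\subset\R^\Sigma$ be the probability simplex. For $z\in\mathcal P(\Sigma)$ and $U$ uniform on $[0,1]$, let $\smp(z,U)$ be the sample from $z$ obtained by inverting its distribution function, for a fixed order on $\Sigma$. Then
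\begin{equation}\label{eq:smp}
\p\big(\smp(z,U)\ne\smp(z',U)\big)\le|\Sigma|^{3/2}\|z-z'\|.
\end{equation}
The letter $C$ denotes constants that may change from line to line. They depend only on the ensemble, on $|\Sigma|$, and on the radius $r$ of the test under consideration. We assume that $n$ is large.

\section{Locality of Low-Degree Polynomials. Main Results}

Fix an arity $k\ge2$, an average degree $d>0$, a finite spin set $\Sigma$, and a law $q$ on a finite set $\Theta$ of types. A \emph{constraint} is an element $e=(\theta;v_1,\dots,v_k)$ of $\Theta\times[n]^k$. An \emph{instance} $G$ is a finite multiset of constraints, and $X_e$ is the multiplicity of $e$ in $G$. We consider two ensembles, each with a noisy copy $G_t$ for $t>0$.
\begin{itemize}
\item \emph{\ER{} ensemble.} Each $k$-subset of $[n]$ independently carries a constraint with probability $\kappa=d\,(k-1)!/n^{k-1}$. The constraint has a type drawn from $q$ and a uniform order. To obtain $G_t$, resample each $k$-subset independently with probability $1-e^{-t}$.
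\item \emph{Regular ensemble.} Here $d$ and $dn/k$ are integers. There are $n$ variables with $d$ ports each, and $dn/k$ constraints with $k$ ports each and independent types drawn from $q$. The two sets of ports are matched uniformly at random. A \emph{switch} picks two independent uniform variable ports and exchanges their partners. To obtain $G_t$, apply $\mathrm{Poisson}(tdn)$ independent switches.
\end{itemize}
For $k=2$ and $|\Theta|=1$ these are $\Gb(n,d/n)$ and the configuration model, with random orientations that an algorithm may ignore. The configuration model is simple with probability bounded below, so events of probability $o(1)$ remain so for uniform simple regular graphs.

The \emph{factor graph} of $G$ joins each constraint to its $k$ variables, and records the type of the constraint and the position in $[k]$ of each edge. Distances and balls $B_r$ refer to this graph. Let $\nu$ be $\mathrm{Poisson}(d)$ or the point mass at $d$, according to the ensemble. Seen from a uniform variable, the factor graph converges locally to a Galton--Watson tree $\T$. Its root $o$ is a variable whose degree has law $\nu$. Every other variable has degree $j$ with probability $j\nu(j)/d$. Every constraint has a type drawn from $q$ and meets its parent in a uniform position.

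A \emph{local rule} $L$ of radius $R$ is a measurable $\Sigma$-valued function of the isomorphism class of a ball of radius $R$, rooted at a variable, whose nodes carry seeds in $[0,1]$. Applying it at every variable with i.i.d.\ uniform seeds gives an assignment $\sigma^L$. A \emph{test} $\varphi$ of radius $r$ is a $[0,1]$-valued function of the isomorphism class of a rooted ball of radius $r$ with spins on its variables. We put
\[
\varphi(G,\sigma)=\frac1n\sum_{v\in[n]}\varphi\big(B_r(G,v),\sigma\big),\qquad \varphi(L)=\E\,\varphi\big(B_r(\T,o),\sigma^L\big).
\]
An \emph{algorithm} is a measurable map $A(G,\omega)\in\Sigma^n$, where $\omega$ is independent of the instance. Its noise sensitivity is
\[
\NS_t(A)=\frac1n\sum_{v\in[n]}\p\big(A_v(G,\omega)\neq A_v(G_t,\omega)\big).
\]
The formal version of Theorem~\ref{thm:inf1} is as follows.

\begin{theorem}[Locality of Stable Algorithms]\label{thm:main}
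Consider either ensemble, and let $c_0=1/(100\log(d+k))$. Let $A$ be an algorithm, $t\in(0,1]$, $\eps\in(0,1/2]$, and let $1\le R\le c_0\log n$ be an integer. There is a random local rule $L$ of radius $R+1$, defined jointly with $(G,\omega)$, such that for every test $\varphi$,
\begin{equation}\label{eq:main}
\E\Big(\big|\varphi(G,A(G,\omega))-\varphi(L)\big|-C\eps\Big)_+\le C\left(\sqrt{\NS_t(A)}+\sqrt{\frac{(1-\eps)^R}{t}}+n^{-1/100}\right).
\end{equation}
\end{theorem}

In $\varphi(L)$ the rule is held fixed, and only the tree and its seeds are averaged. The rule has to be random because the statistics of $A$ need not concentrate. Stability at noise level $t$ thus yields a radius of order $\eps^{-1}\log(1/(\eps t))$. Conversely, a fixed local rule has $\NS_t=O(t)$, so the theorem characterizes the limiting statistics of stable algorithms.

We say that $A$ has \emph{complexity at most $D$} if it has one of the following forms. The polynomials, functions and circuits involved may depend arbitrarily on $\omega$.
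\begin{enumerate}[(a)]
\item \emph{Rounded polynomial.} There are $\R^\Sigma$-valued polynomials $p_v$ in $(X_e)$, of degree at most $D$, with $\E\sum_v\|p_v\|^2\le Dn$. The spin $A_v$ is $\smp(\bar p_v,U_v)$, where $\bar p_v$ is the Euclidean projection of $p_v$ onto $\mathcal P(\Sigma)$ and the $U_v$ are fresh uniform variables included in $\omega$.
\item \emph{Polynomial threshold function.} Each $A_v$ is a function of the signs of at most $D$ real polynomials in $(X_e)$ of degree at most $D$. No normalization is required.
\item \emph{Circuit.} Each indicator $1\{A_v=s\}$ is computed from the bits $1\{X_e\ge1\}$ by an AND/OR/NOT circuit of unbounded fan-in, depth at most $h$ and size at most $W$, where $W\ge n$ and $(\log W)^{2h+2}\le D$.
\end{enumerate}
For $\Sigma=\{\pm1\}$, form (a) includes truncating a real polynomial to $[-1,1]$ and rounding at random. (We do not analyze the sequential rounding of \cite{EG}.) Our results for form (b), and only those, rely on the recent preprint \cite{OAI}.

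Given payoffs $\psi_\theta:\Sigma^k\to[0,1]$, write $\psi_e(\sigma)=\psi_\theta(\sigma_{v_1},\dots,\sigma_{v_k})$ and define
\[
\val(G,\sigma)=\frac1n\sum_{e\in G}\psi_e(\sigma),\qquad \val(L)=\frac1k\,\E\sum_{e\sim o}\psi_e(\sigma^L),\qquad \LOC=\sup_L\val(L).
\]
The supremum is over local rules of all finite radii.

\begin{theorem}[Optimality of Local Algorithms]\label{thm:ldp}
Consider either ensemble. Fix payoffs, a finite family of tests, and $\eps>0$. There is $\delta>0$ such that, for all large $n$, every algorithm $A$ of complexity at most $n^\delta$ satisfies both of the following with probability at least $1-n^{-\delta}$.
\begin{enumerate}[(i)]
\item Some local rule $L$ has $|\varphi(G,A(G,\omega))-\varphi(L)|\le\eps$ for all $\varphi$ in the family.
\item $\val(G,A(G,\omega))\le\LOC+\eps$.
\end{enumerate}
\end{theorem}

In (i) a single rule matches all the tests, so the theorem also applies under global side conditions, such as the balance of a bisection. The reverse simulation is essentially known \cite{GJW,Wein,BH}. We include a short proof that covers both ensembles.

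\begin{theorem}\label{thm:conv}
For every $\eps>0$ there is a constant $D$ and, for each $n$, a rounded polynomial of complexity at most $D$ whose value is at least $\LOC-\eps$ with probability $1-o(1)$. Its coefficients are bounded by $D$, and every monomial of $p_v$ is a product of distinct constraints forming a tree that contains $v$.
\end{theorem}

The last two theorems determine the low-degree threshold.

\begin{corollary}\label{cor:threshold}
Let $D_n\to\infty$ with $D_n=n^{o(1)}$. In either ensemble, every value below $\LOC$ is reached with probability $1-o(1)$ by some algorithm of complexity at most $D_n$. Every such algorithm reaches a given value above $\LOC$ with probability $o(1)$.
\end{corollary}

We give two illustrations. Suppose polynomials of degree $n^{o(1)}$ cut $\alpha n$ edges of a random $d$-regular graph with probability bounded below. Then $\LOC\ge\alpha$, so a single linear-time local algorithm cuts $(\alpha-\eps)n$ edges in expectation in \emph{every} $d$-regular graph of large enough girth. In the other direction, the extended Parisi bound of \cite{JMSS} for local algorithms on even Max-CSPs of large density now holds for all algorithms of complexity $n^{o(1)}$.

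\section{Preliminary Results}

\subsection{Analytic Preliminaries}

The first lemma lets us add up the effects of several disjoint switches.

\begin{lemma}\label{lem:enflo}
Let $\tau_1,\dots,\tau_m$ be commuting involutions of a finite set, let $\rho$ be uniform on that set, and let $F$ take values in a Euclidean space. Then
\[
\E\|F(\tau_1\cdots\tau_m\rho)-F(\rho)\|^2\le\sum_{i}\E\|F(\tau_i\rho)-F(\rho)\|^2.
\]
\end{lemma}
\begin{proof}
The maps $F\mapsto F\circ\tau_i$ are commuting orthogonal involutions of $L^2$. On a joint eigenspace with eigenvalues $s_i\in\{\pm1\}$, the claim reads $(1-\prod_is_i)^2\le\sum_i(1-s_i)^2$, which is true.
\end{proof}

The second lemma turns a noise-stable algorithm into a function with small Dirichlet energy.

\begin{lemma}\label{lem:smooth}
Let $(G_t)$ be a stationary reversible Markov chain on a finite set, with generator $-\mathcal L$. Let $A$ map this set to $\Sigma^n$, and let $z_v(G)\in\mathcal P(\Sigma)$ be the law of $A_v(G_t)$ given $G_0=G$. Then $z=(z_v)_{v\in[n]}$ satisfies $\E\langle z,\mathcal Lz\rangle\le n/(2t)$.
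\end{lemma}
\begin{proof}
Let $y_v$ be the unit vector indexed by $A_v$. Then $\|y\|^2=n$ and $z=e^{-t\mathcal L}y$. Expand $y$ in eigenfunctions and use $se^{-2ts}\le1/(2t)$ for $s\ge0$.
\end{proof}

\subsection{Frames and Planting}

A \emph{frame} consists of $n$ variables with degrees $d_v$ and $m$ constraints with types, where $\sum_vd_v=km=:M$. Variable $v$ has $d_v$ numbered ports, and each constraint has $k$. The \emph{kind} of a node is its degree if it is a variable and its type if it is a constraint. Let $\nu_n$ and $q_n$ be the empirical laws of degrees and types. The frame is \emph{typical} if
\begin{equation}\label{eq:typ}
\max_vd_v\le\log n,\qquad \sum_j(1+j)|\nu_n(j)-\nu(j)|+\sum_\theta|q_n(\theta)-q(\theta)|\le n^{-1/3}.
\end{equation}
In particular $|M/n-d|\le n^{-1/3}$. Let $\Omega$ be the set of bijections $\pi$ from variable ports to constraint ports. Each $\pi$ defines an instance. We call the pairs $(a,\pi(a))$ its \emph{links}. A switch replaces $\pi$ by $\pi\circ(a\,b)$, where $(a\,b)$ is a transposition.

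To \emph{insert} a pair of ports $(a,c)$ into $\pi$ is to replace $\pi$ by $\pi\circ(a\,b)$ with $b=\pi^{-1}(c)$. This equals $(c\,c')\circ\pi$ with $c'=\pi(a)$, so the operation is symmetric in the two sides. For a partial matching $Q$ of ports, let $\pi^Q$ be the result of inserting its pairs one after another. Let $\Omega_Q$ be the set of bijections that contain $Q$.

\begin{lemma}\label{lem:plant}
The bijection $\pi^Q$ does not depend on the order of insertion. If $\pi$ is uniform on $\Omega$, then $\pi^Q$ is uniform on $\Omega_Q$.
\end{lemma}
\begin{proof}
Suppose $(a,c)$ uses no port of a partial matching $Q_0$. Inserting it maps $\Omega_{Q_0}$ into $\Omega_{Q_0\cup\{(a,c)\}}$. The preimages of an element $\rho$ are the $M-|Q_0|$ bijections $\rho\circ(a\,b)$ with $b$ not used by $Q_0$. This gives uniformity by induction.

Now let $a$ be a variable port not used by $Q$. Start at $a$, and follow alternately a link of $\pi$ and a pair of $Q$, until a constraint port not used by $Q$ is reached. By induction on $|Q|$ this port is $\pi^Q(a)$, since inserting $(a_1,c_1)$ joins the path that ends at $c_1$ to the path that starts at $a_1$. This description does not involve the order.
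\end{proof}

\subsection{Properties of the Decorated Tree}\label{sec:tree}

Fix a typical frame and $\eps\in(0,1/2]$. We decorate $\T$ with three independent kinds of data.
\begin{itemize}
\item The edges at each variable are numbered in a uniformly random order. These are its ports.
\item Each node $w$ gets an independent \emph{label} $\ell(w)$, uniform among the nodes of the frame of the same kind. If there are none, the label is $*$, which is read as variable $1$ when used as an index.
\item Each edge is independently \emph{open} with probability $1-\eps$.
\end{itemize}
A finite subtree $Q$ is \emph{valid} if its labels are distinct nodes of the frame. Its edges then name a partial matching of ports, also denoted by $Q$. For invalid $Q$ we set $\pi^Q=\pi$.

The ports of a node that lead away from the root are \emph{outgoing}. Numbering children in the order of these ports gives each node an \emph{address}, a finite sequence of positive integers. A \emph{shape} is a nonempty deterministic set $H$ of addresses that is closed under taking prefixes. Let $H_j$ be the shape of all addresses of length at most $j$. The \emph{cluster} $Q(H)$ is the rooted subtree, recorded with its labels and port numbers, of those nodes that have an address in $H$ and are joined to $o$ by open edges.

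For comparison, let $(\pi,x)$ be uniform on $\Omega\times[n]$. Let $\T^*$ be the tree of non-backtracking walks from $x$ in the factor graph of $\pi$, with each walk labeled by its endpoint. Open its edges independently with probability $1-\eps$, using coins that are indexed by addresses and independent of $(\pi,x)$. Let $Q^*(H)$ be the corresponding cluster. Put
\[
R_0=\Big\lfloor\frac{\log n}{48\log(d+k)}\Big\rfloor,
\]
and let $\mathcal G$ be the event that $B_{2R_0}(\pi,x)$ is a tree whose nodes have at most $n^{1/6}$ ports in total. The following lemma says that planting a cluster produces an ordinary random instance.

\begin{lemma}\label{lem:couple}
We have $\p(\mathcal G^c)\le Cn^{-1/8}$. Let $H\subseteq H_{R_0}$ be a shape, and let $\pi$ be uniform and independent of the decorated tree $\T$. Then:
\begin{enumerate}[(i)]
\item The law of $(Q(H),\pi^{Q(H)})$ is within $Cn^{-1/8}$ of that of $(Q^*(H),\pi)$ in total variation. In particular, $(\pi^{Q(H)},\ell(o))$ is within $Cn^{-1/8}$ of uniform on $\Omega\times[n]$.
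\item With probability at least $1-Cn^{-1/24}$, the cluster $Q(H)$ is \emph{good}, meaning that it is valid and its nodes have at most $n^{1/12}$ ports.
\end{enumerate}
\end{lemma}
\begin{proof}
The expected number of ports in $B_{2R_0}(\T,o)$ is at most $C(d+k)^{2R_0}\le Cn^{1/24}$. Explore $\T$ and $\T^*$ breadth first, one outgoing port at a time. By \eqref{eq:typ}, the label $\ell(o)$ is within $n^{-1/3}$ of uniform in total variation, and:
\begin{quote}
$(\dagger)$ Given the past, the label and entry port of a new child in $\T$ are within $Cn^{-1/3}$ of a uniform port on the appropriate side of the frame.
\end{quote}
In $\T^*$ the new port is uniform among those not yet matched. While at most $n^{1/6}$ ports have been seen, it is within $Cn^{-5/6}$ of a uniform port, and it belongs to a node already seen with probability at most $Cn^{-5/6}$. We couple the two explorations step by step and use the same coins. Except with probability
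\[
Cn^{1/6}n^{-1/3}+Cn^{1/24}n^{-1/6}\le Cn^{-1/8},
\]
the two balls of radius $2R_0$ coincide, are valid, and have at most $n^{1/6}$ ports. This bounds $\p(\mathcal G^c)$, and together with Markov's inequality it gives (ii).

It also shows that $Q(H)$ and $Q^*(H)$ are within $Cn^{-1/8}$ in law. Let $Q$ be a valid value of the cluster. The event $\{Q^*(H)=Q\}$ says that $x$ is the root label of $Q$, that $\pi\in\Omega_Q$, and that certain coins determined by $Q$ and $H$ take prescribed values. Given this event, $\pi$ is uniform on $\Omega_Q$. By Lemma~\ref{lem:plant}, so is $\pi^{Q(H)}$ given $Q(H)=Q$. This proves (i).
\end{proof}

\subsection{Probabilistic Bounds on Low-Complexity Algorithms}

We use three facts about functions of a uniform $\xi\in\{0,1\}^N$. Write $\xi^i$ for $\xi$ with bit $i$ flipped.
\begin{enumerate}[(F1)]
\item A polynomial $f$ of degree $\Delta$ has $\sum_i\E(f(\xi)-f(\xi^i))^2\le4\Delta\,\E f^2$, by Parseval's identity.
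\item If $f$ has degree at most $\Delta\ge1$ and $g=1\{f\ge0\}$, then $\sum_i\p(g(\xi)\ne g(\xi^i))\le8\Delta\sqrt N$ \cite{OAI}.
\item If $g$ is computed by a circuit of size $W$ and depth $h$, then $\sum_i\p(g(\xi)\ne g(\xi^i))\le(C\log W)^{h-1}$ for $h\ge2$ \cite{Bop}.
\end{enumerate}
We transfer them to our ensembles by embedding a random cube in the space of instances.

\begin{lemma}\label{lem:stable}
In either ensemble, an algorithm of complexity at most $D$, with $D\ge1$, satisfies $\NS_t(A)\le CD^2\sqrt t\,\log n+C/n$ for $0<t\le1/4$.
\end{lemma}
\begin{proof}
Let $N=\lfloor1/(4t)\rfloor$. We construct random instances $G(\xi)$, $\xi\in\{0,1\}^N$, with two properties. First, each pair $(G(\xi),G(\xi^i))$ has the law of $(G,G_t)$. Second, on an event $\mathcal E$ of probability at least $1-C/n$, each $X_e(G(\xi))$ depends on at most $C\log n$ bits of $\xi$.

In the \ER{} ensemble, take two independent instances $G^0,G^1$. Independently put each $k$-subset in block $i\in[N]$ with probability $1-e^{-t}$ for each $i$, and in no block otherwise. Let $G(\xi)$ agree with $G^{\xi_i}$ on block $i$ and with $G^0$ outside the blocks. Both properties are clear.

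In the regular ensemble, fix the types and let $\pi$ be uniform. Let $g_1,\dots,g_N$ be independent products of $\mathrm{Poisson}(tM)$ uniform transpositions of variable ports, and let $G(\xi)$ be the instance of $\pi_\xi=\pi g_1^{\xi_1}\cdots g_N^{\xi_N}$. Raising $\xi_i$ from $0$ to $1$ multiplies $\pi_\xi$ on the right by $w^{-1}g_iw$, where $w$ is the product of the later factors. The permutation $g_i$ is independent of $(\pi_\xi,w)$ and its law is invariant under conjugation. With reversibility, this gives the first property. Next, regard all the transpositions as edges of a multigraph on the variable ports. Exploring a component is dominated by a $\mathrm{Poisson}(1/2)$ branching process. So with probability $1-C/n$ every component has at most $C\log n$ edges. The port $\pi_\xi(a)$ depends only on those $\xi_i$ for which $g_i$ contributes an edge to the component of $a$. Each $X_e$ is determined by the partners of at most $dk$ ports, which gives the second property.

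On $\mathcal E$, a polynomial of degree $D$ in $(X_e)$ has degree at most $CD\log n$ in $\xi$. We apply (F1)--(F3) for fixed $\omega$ and a fixed cube, and then average over $i\in[N]$ and over all randomness. The event $\mathcal E^c$ contributes at most $C/n$ to $\NS_t(A)$. On $\mathcal E$ we treat the three forms in turn.

For form (a), (F1) bounds the mean of $1_{\mathcal E}\,n^{-1}\|p(G(\xi))-p(G(\xi^i))\|^2$ by $CD^2\log n/N$. Projection is a contraction, so \eqref{eq:smp} and Cauchy--Schwarz give a contribution of at most $CD\sqrt{t\log n}$. For form (b), the sign of $f$ is determined by $1\{f\ge0\}$ and $1\{-f\ge0\}$, so (F2) gives $CD^2\log n/\sqrt N$. For form (c), write each input bit as a DNF of size $n^C$ in $\xi$. The resulting circuit has size $W^C$ and depth $h+2$, so (F3) gives $|\Sigma|(C\log W)^{h+1}/N\le CDt$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first prove a version of the theorem for a fixed frame and an algorithm whose outputs are probability vectors. For $z:\Omega\to\mathcal P(\Sigma)^n$ define the \emph{sensitivity}
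\[
S(z)=\frac Mn\,\E\|z(\pi)-z(\pi\circ(a\,b))\|^2,
\]
where $\pi,a,b$ are uniform and independent. Given a test $\varphi$ of radius $r$, let $\Phi(\pi,v)$ be the mean of $\varphi(B_r(\pi,v),\sigma)$ when the spins $\sigma_u\sim z_u(\pi)$ are independent. Let $\bar\Phi(\pi)=n^{-1}\sum_v\Phi(\pi,v)$.

\begin{proposition}\label{prop:frame}
Fix a typical frame, a map $z$ with $S(z)\le S$ where $S\ge1$, a number $\eps\in(0,1/2]$, and an integer $1\le R\le R_0/2$. There are local rules $(L_\pi)_{\pi\in\Omega}$ of radius $R+1$ such that, for every test $\varphi$ and for uniform $\pi$,
\[
\E\big(|\bar\Phi(\pi)-\varphi(L_\pi)|-C\eps\big)_+\le C\Big(\sqrt{(1-\eps)^RS}+n^{-1/100}\Big).
\]
\end{proposition}

The rule is defined as follows. Use the seeds to generate the decoration of Section~\ref{sec:tree}, together with an independent uniform variable $U_w$ at each variable $w$. The seed of a constraint supplies the coins of its $k$ edges, and also one uniform number per edge, by which each variable orders its edges. Let $Q_w$ be the subtree of nodes within distance $R$ of $w$ that are joined to $w$ by open edges. The rule $L_\pi$ outputs
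\begin{equation}\label{eq:rule}
\sigma_w=\smp\big(z_{\ell(w)}(\pi^{Q_w}),U_w\big).
\end{equation}
This depends only on the seeded ball of radius $R+1$ around $w$. On balls that are not trees the rule outputs a fixed spin.

In proving the estimate we may assume that $R\ge r$ and $S\le\sqrt n$. Otherwise its right side is at least $1$ for suitable $C$, because $(1-\eps)^R\ge2^{-R}\ge n^{-1/48}$.

\subsection{The Effect of One Layer}

Let $F(\pi,x)$ be a function on $\Omega\times[n]$ with values in the unit ball of a Euclidean space. The \emph{influence} of a link $\lambda=(a,c)$ of $\pi$ is
\[
I_\lambda(\pi,x)=\E_b\|F(\pi,x)-F(\pi\circ(a\,b),x)\|^2=\E_{c'}\|F(\pi,x)-F((c\,c')\circ\pi,x)\|^2,
\]
where $b$ and $c'$ are uniform ports. Let $\dist(x,\lambda)$ be the distance from $x$ to the nearer end of $\lambda$. The following lemma is the key estimate.

\begin{lemma}\label{lem:layer}
Let $H$ be a shape, let $0\le j<R_0$, and put $Q=Q(H\cap H_j)$ and $Q'=Q(H\cap H_{j+1})$. Then
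\[
\E\big\|F(\pi^{Q'},\ell(o))-F(\pi^Q,\ell(o))\big\|^2\le(1-\eps)^j\,\E\Big[1_{\mathcal G}\sum_{\lambda:\,\dist(x,\lambda)=j}I_\lambda(\pi,x)\Big]+Cn^{-1/24}.
\]
On the left $\pi$ is uniform and independent of $\T$. On the right $(\pi,x)$ is uniform.
\end{lemma}
\begin{proof}
Suppose that the nodes at depth $j$ are variables. The other case is the same with the two sides exchanged. The integrand on the left is at most $4$. By Lemma~\ref{lem:couple}(ii), we may restrict to good $Q$ at a cost of $Cn^{-1/24}$.

Condition on a good $Q$ with root label $x$. Condition also on the set $\partial$ of outgoing ports at depth $j$ of $Q$ that lead to nodes of $Q'$. The bijection $\rho=\pi^Q$ is uniform on $\Omega_Q$. The cluster $Q'$ adds one pair $(a,c_a)$ for each $a\in\partial$, and these pairs are independent of $\rho$. By $(\dagger)$ and $|\partial|\le n^{1/12}$, we may take the $c_a$ to be independent uniform ports at a cost of $Cn^{-1/4}$. The ports $b_a=\rho^{-1}(c_a)$ are then independent, uniform, and independent of $\rho$.

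Let $\mathcal E$ be the event that the $b_a$ are distinct and that none belongs to a node of $Q$. Except with probability $Cn^{-5/6}\log n$, the event $\mathcal E$ holds and $Q'$ is valid. In that case Lemma~\ref{lem:plant} gives
\[
\pi^{Q'}=\rho\circ\prod_{a\in\partial}(a\,b_a).
\]
Fix ports $(b_a)$ for which $\mathcal E$ holds. The maps $\rho\mapsto\rho\circ(a\,b_a)$ are commuting involutions of $\Omega_Q$, so Lemma~\ref{lem:enflo} applies. We then drop the indicator of $\mathcal E$ from the resulting bound and average over $(b_a)$. This yields
\begin{equation}\label{eq:layer}
\E\big\|F(\pi^{Q'},\ell(o))-F(\pi^Q,\ell(o))\big\|^2\le\E\,J(Q,\pi^Q)+Cn^{-1/24}.
\end{equation}
Here, for good $Q$, the quantity $J(Q,\rho)$ is the sum of $I_\lambda(\rho,x)$ over the links $\lambda$ of $\rho$ at all outgoing ports at depth $j$ of $Q$. For other $Q$ it is zero.

We have $0\le J\le4n^{1/12}$. Put $Q^*=Q^*(H\cap H_j)$. Lemma~\ref{lem:couple} gives
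\[
\E\,J(Q,\pi^Q)\le\E\big[1_{\mathcal G}\,J(Q^*,\pi)\big]+Cn^{1/12-1/8}.
\]
Now fix $(\pi,x)$ in $\mathcal G$. This fixes all the influences, while the coins remain independent. A link counted in $J(Q^*,\pi)$ is at distance $j$ from $x$, and the unique path of length $j$ from $x$ to that link must be open. For each link this has probability $(1-\eps)^j$. Together with \eqref{eq:layer}, this proves the lemma.
\end{proof}

\subsection{Consistency of Nearby Simulations}

Write $x=\ell(o)$ and define $\Lambda(\pi)=\E[\Phi(\pi^{Q_o},x)\mid\pi]$. This is the mean of the test in the instance simulated by the root. We show that it is close to the mean of the test under the rule.

\begin{lemma}\label{lem:consist}
$\E\big(|\varphi(L_\pi)-\Lambda(\pi)|-C\eps\big)_+\le C\big(\sqrt{(1-\eps)^RS}+n^{-1/48}\big)$.
\end{lemma}
\begin{proof}
Fix $\pi$. For variables $w\in B_r(\T,o)$, let $\sigma'_w=\smp(z_{\ell(w)}(\pi^{Q_o}),U_w)$. Except with probability $C\eps+Cn^{-1/24}$, all edges of $B_r(\T,o)$ are open and $Q_o$ is valid. On this event the labels give an isomorphism from $B_r(\T,o)$ to $B_r(\pi^{Q_o},x)$. Hence the mean of $\varphi(B_r(\T,o),\sigma')$ over the $U_w$ equals $\Phi(\pi^{Q_o},x)$. Comparing $\sigma'$ with \eqref{eq:rule} by means of \eqref{eq:smp}, we get
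\[
|\varphi(L_\pi)-\Lambda(\pi)|\le C\eps+Cn^{-1/24}+C\,\Gamma(\pi),
\]
where
\[
\Gamma(\pi)=\E\Big[\sum_{w}\big\|z_{\ell(w)}(\pi^{Q_w})-z_{\ell(w)}(\pi^{Q_o})\big\|\ \Big|\ \pi\Big].
\]
The sum is over variables $w$ joined to $o$ by an open path of length at most $r$.

The tree $\T$ is a local limit of finite graphs rooted at a uniform variable, and its decoration is generated from i.i.d.\ seeds. It therefore obeys the mass transport principle \cite{AL}: $\E\sum_wf(o,w)=\E\sum_wf(w,o)$ for every nonnegative isomorphism-invariant function $f$ of the decorated tree and two of its variables. Exchanging $o$ and $w$ gives
\[
\Gamma(\pi)=\E\Big[\sum_{w}\big\|z_x(\pi^{Q_o})-z_x(\pi^{Q_w})\big\|\ \Big|\ \pi\Big].
\]

For an address $u$ of length at most $r$, let $H^u$ be the set of addresses within tree distance $R$ of $u$. Since $R\ge r$, it is a shape, and
\[
H_{R-r}\subseteq H^u\subseteq H_{R+r}\subseteq H_{R_0}.
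\]
If $w$ has address $u$ and is joined to $o$ by an open path, then $Q_w=Q(H^u)$. Also $Q_o=Q(H_R)$. Both clusters are obtained from $Q(H_{R-r})$ by adding at most $2r$ layers. We apply Lemma~\ref{lem:layer} to $F(\pi,x)=z_x(\pi)$, for which $\E\sum_\lambda I_\lambda=S(z)$. By the triangle inequality in $L^2$,
\[
\E\big\|z_x(\pi^{Q(H_R)})-z_x(\pi^{Q(H^u)})\big\|^2\le(4r)^2\big((1-\eps)^{R-r}S+Cn^{-1/24}\big).
\]
By Cauchy--Schwarz, $\E\,\Gamma(\pi)$ is at most the square root of the right side times $\sum_{u\in H_r}\p(u\in\T)^{1/2}$. This sum is finite, because $\p(u\in\T)$ is a product of at most $r$ tail probabilities of Poisson or bounded offspring numbers. Since $(1-\eps)^{-r}\le2^r$, the lemma follows.
\end{proof}

\subsection{The Simulation Reproduces Its Environment}

Lemma~\ref{lem:couple} already shows that $\Lambda$ and $\bar\Phi$ have nearly the same mean. We need them to be close for most individual $\pi$.

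\begin{lemma}\label{lem:quenched}
$\E|\Lambda(\pi)-\bar\Phi(\pi)|\le Cn^{-1/100}$.
\end{lemma}
\begin{proof}
Write $Q=Q_o$. We first show that planting $Q$ has little effect at an unrelated location. Let $F(\pi)=n^{-1/2}(\Phi(\pi,y))_{y\in[n]}$, which does not depend on $x$. Balls of radius $r$ have at most $C\log^rn$ nodes. So a switch $\pi\to\pi'$ alters at most $C\log^rn$ of the balls $B_r(\pi,y)$. For every other $y$, \eqref{eq:smp} and Cauchy--Schwarz give
\[
|\Phi(\pi,y)-\Phi(\pi',y)|^2\le C\log^rn\sum_{v\in B_r(\pi,y)}\|z_v(\pi)-z_v(\pi')\|^2.
\]
Summing over $y$, the influences of $F$ satisfy $\E\sum_\lambda I_\lambda\le CS\log^{2r}n$.

Fix $\pi$, a link $\lambda$, and $j<R_0$. At most $n^{1/6}$ variables $x$ satisfy both $\mathcal G$ and $\dist(x,\lambda)=j$, because they all lie in the ball of radius $2R_0$ around any one of them. The bound in Lemma~\ref{lem:layer} is therefore at most
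\[
Cn^{-5/6}S\log^{2r}n+Cn^{-1/24}\le Cn^{-1/24}.
\]
We sum the $R\le C\log n$ layers of $Q$ in $L^2$. For $y$ uniform and independent of everything else, this gives
\begin{equation}\label{eq:far}
\E|\Phi(\pi^Q,y)-\Phi(\pi,y)|\le CRn^{-1/48}\le Cn^{-1/50}.
\end{equation}
The same bound follows for $\bar\Phi$, and hence for $f(\pi,y)=\Phi(\pi,y)-\bar\Phi(\pi)$. Put $g(\pi)=\E[f(\pi^Q,x)\mid\pi]$. Then $\E|\Lambda-\bar\Phi-g|\le Cn^{-1/50}$, and it remains to show that $\E g^2\le Cn^{-1/50}$.

Let $(Q',x')$ be an independent copy of $(Q,x)$, so that
\[
\E g^2=\E\big[f(\pi^Q,x)\,f(\pi^{Q'},x')\big].
\]
By Lemma~\ref{lem:couple}(i), the pair $(\pi^Q,x)$ is within $Cn^{-1/8}$ of uniform, and it is independent of $Q'$. By \eqref{eq:far} and $|f|\le1$, we may replace the first factor by $f((\pi^Q)^{Q'},x)$ at a cost of $Cn^{-1/50}$. Likewise we may replace the second by $f((\pi^{Q'})^Q,x')$.

Given a good $Q$, each new node in the exploration of $Q'$ takes a label used by $Q$ with probability at most $Cn^{-1/3}$, by $(\dagger)$ and the near uniformity of the root label. So, except with probability $Cn^{-1/24}$, both clusters are good and their labels are disjoint. In that case $(\pi^Q)^{Q'}=(\pi^{Q'})^Q$ by Lemma~\ref{lem:plant}. Finally, two applications of Lemma~\ref{lem:couple}(i) show that $((\pi^Q)^{Q'},x,x')$ is within $Cn^{-1/8}$ of uniform on $\Omega\times[n]^2$. Under the uniform law $f(\pi,x)f(\pi,x')$ has mean zero, because $\sum_yf(\pi,y)=0$. Thus $\E g^2\le Cn^{-1/50}$.
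\end{proof}

Lemmas~\ref{lem:consist} and~\ref{lem:quenched} prove Proposition~\ref{prop:frame}.

\subsection{Completion of the Proof}

For large $n$ we have $R\le c_0\log n\le R_0/2$. For bounded $n$ the theorem holds with a constant rule and a large $C$. Fix $\omega$, and let $z_v(G)$ be the law of $A_v(G_t,\omega)$ given $G$. Let $\eta_v\in[0,1]$ be the probability that a sample from $z_v(G)$ differs from $A_v(G,\omega)$. Then $\E\,n^{-1}\sum_v\eta_v=\NS_t(A)$, where $\omega$ is averaged too. Balls of radius $r$ have sizes with bounded second moment. A union bound and Cauchy--Schwarz give
\begin{equation}\label{eq:soft}
\E\big|\varphi(G,A(G,\omega))-\bar\Phi\big|\le\E\,\frac1n\sum_v|B_r(G,v)|\,\eta_v\le C\sqrt{\NS_t(A)}.
\end{equation}
It remains to apply Proposition~\ref{prop:frame} to $z$, uniformly in $\omega$. We take $L=L_\pi$ when the frame is typical, and a constant rule otherwise.

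\medskip\noindent\emph{The regular ensemble.} By Chebyshev's inequality the frame is typical with probability at least $1-Cn^{-1/3}$. Given the frame, $\pi$ is uniform. The noise performs switches at rate $M$, so its Dirichlet form at $z$ equals $nS(z)/2$. Lemma~\ref{lem:smooth} gives $S(z)\le1/t$. Proposition~\ref{prop:frame} and \eqref{eq:soft} now give \eqref{eq:main}.

\medskip\noindent\emph{The \ER{} ensemble.} Put
\[
\mathcal D(G)=\sum_{e\in G}\|z(G)-z(G-e)\|^2.
\]
The noise resamples each $k$-subset at rate one. Keeping only the transitions between an occupied and an empty subset shows that its Dirichlet form at $z$ is at least $(1-\kappa)\E\,\mathcal D(G)$. Lemma~\ref{lem:smooth} gives $\E\,\mathcal D(G)\le n/t$.

To obtain a uniform bijection we pass to a Poisson model. Let $G^\circ$ consist of $\mathrm{Poisson}(\mu)$ independent constraints, where $\mu=dn/(k(1-\kappa))$. Each has a type drawn from $q$ and $k$ independent uniform variables. Number the ports of each variable at random. Given the frame, the resulting bijection $\pi$ is uniform.

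Call a constraint \emph{offending} if it repeats a variable or has the same variable set as another constraint. Call $G^\circ$ \emph{simple} if it has no offending constraint. The $k$-subsets carry independent Poisson numbers of constraints with mean $\kappa'=\kappa/(1-\kappa)$. Hence $G^\circ$ conditioned to be simple has the law of $G$. The expected number of offending constraints is at most $\mu(k^2/n+\kappa')\le C$, and
\[
\p(G^\circ\text{ is simple})\ge\exp\Big(-\frac{\mu k^2}n-\binom nk\frac{\kappa'^2}2\Big)\ge\frac1C.
\]

The frame of $G^\circ$ is typical with probability at least $1-Cn^{-1/7}$. Indeed, each degree is within $C/n$ of $\mathrm{Poisson}(d)$ in total variation, and exceeds $\log n$ with probability $n^{-\omega(1)}$. Adding a constraint changes the number of nodes of a given kind by at most $k$, so this number has variance at most $k^2\mu$ by the Poisson Poincar\'e inequality. On the event that all degrees are at most $\log n$, the sum in \eqref{eq:typ} thus has mean at most $Cn^{-1/2}\log^2n$, and Markov's inequality applies.

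Extend $z$ by a constant value to instances that are not simple. If $G^\circ$ is not simple, only offending constraints contribute to $\mathcal D(G^\circ)$, and each contributes at most $2n$. Therefore
\begin{equation}\label{eq:del}
\E\,\mathcal D(G^\circ)\le n/t+Cn\le Cn/t.
\end{equation}
We now compare switches with deletions. A switch touches two independent uniform constraints $e,e'$. Deleting them before or after the switch leaves the same instance, and the switch preserves the uniform law. Hence, given the frame,
\begin{align*}
S(z)&\le\frac{4k}{nm}\,\E\Big[\sum_{e,e'}\big\|z(G^\circ)-z(G^\circ\setminus\{e,e'\})\big\|^2\ \Big|\ \text{frame}\Big]\\
&\le\frac{8k}{nm}\,\E\Big[m\,\mathcal D(G^\circ)+\sum_e\mathcal D(G^\circ-e)\ \Big|\ \text{frame}\Big].
\end{align*}
The Mecke formula for Poisson processes gives $\E\sum_e\mathcal D(G^\circ-e)=\mu\,\E\,\mathcal D(G^\circ)$. Typical frames have $m\ge n/C$. So \eqref{eq:del} yields $\E[S(z)1\{\text{typical}\}]\le C/t$.

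Apply Proposition~\ref{prop:frame} to each typical frame with $S=1+S(z)$, and average using Jensen's inequality. The quantity being bounded is nonnegative, so conditioning on simplicity costs only a factor $C$. With \eqref{eq:soft}, this proves \eqref{eq:main} and completes the proof of Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:ldp}}

We first express the objective through a test. For $K\ge d$, define the test of radius $2$
\[
\varphi_K=\frac{1\{\deg(o)\le K\}}K\sum_{e\sim o}\psi_e,
\]
where constraints are counted with multiplicity. For all $\sigma$ and all local rules $L$,
\begin{equation}\label{eq:trunc}
\val(G,\sigma)\le\frac Kk\varphi_K(G,\sigma)+\frac1n\sum_vd_v1\{d_v>K\},\qquad\frac Kk\varphi_K(L)\le\LOC.
\end{equation}
The degree term vanishes in the regular ensemble. In the \ER{} ensemble it has variance $O(1/n)$, and its mean is at most $\eps/4$ once $K$ is large. Fix such a $K$ with $K\ge k$. The degree term is then at most $\eps/2$ with probability $1-O(1/n)$.

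Add $\varphi_K$ to the family of tests, and put $\eps_1=k\eps/(2K)\le\eps$. Let $C$ be the largest constant in \eqref{eq:main} over this family, and set
\[
\eps_2=\min\Big(\frac12,\frac{\eps_1}{2C}\Big),\qquad\delta=\min\Big(\frac{c_0\eps_2}{16},\frac1{200}\Big),\qquad t=n^{-12\delta},\qquad R=\lfloor c_0\log n\rfloor.
\]
If $A$ has complexity at most $n^\delta$, Lemma~\ref{lem:stable} gives $\NS_t(A)=O(n^{-4\delta}\log n)$. Moreover,
\[
(1-\eps_2)^R/t\le2n^{-c_0\eps_2+12\delta}\le2n^{-4\delta}.
\]
Apply Theorem~\ref{thm:main} with $\eps_2$ in place of $\eps$. By Markov's inequality and a union bound, the rule $L$ satisfies $|\varphi(G,A(G,\omega))-\varphi(L)|\le\eps_1$ for all tests in the family, except with probability $O(n^{-2\delta}\sqrt{\log n})$. This gives (i), and \eqref{eq:trunc} then gives (ii). The total failure probability is below $n^{-\delta}$ for large $n$.\qed

\section{Polynomial Representation and Proof of Theorem~\ref{thm:conv}}

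The argument is the inclusion--exclusion expansion of \cite{GJW,Wein}. Choose a local rule $L$ of even radius $R$ with $\val(L)\ge\LOC-\eps/2$. Let $\omega$ supply a seed to every variable and every potential constraint. Both ensembles converge locally in probability to $\T$, and their degrees have bounded second moments. Hence $\val(G,\sigma^L)\to\val(L)$ in probability.

Fix $v$. Call a set $T$ of potential constraints a \emph{$v$-tree} if its factor graph is a tree that contains $v$ and has depth at most $R$ from $v$. The empty set is allowed. Let $f(T)\in\R^\Sigma$ be the unit vector indexed by the output of $L$ at $v$ on $T$. Let $\partial T$ be the set of constraints of $T$ with no constraint below them, and define
\[
g(T)=\sum_{Y\subseteq\partial T}(-1)^{|Y|}f(T\setminus Y),\qquad p_v=\sum_{T:\,|T|\le\Delta}g(T)\prod_{e\in T}X_e,
\]
where the second sum is over $v$-trees. Then $\|g(T)\|\le2^{|T|}$. By M\"obius inversion, $f(T)$ is the sum of $g(T')$ over the $v$-trees $T'\subseteq T$.

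Let $N_v$ be the number of constraints in $B_R(G,v)$. In all cases
\[
\|p_v\|\le\sum_j\binom{N_v}j2^j=3^{N_v}.
\]
In the regular ensemble $N_v$ is bounded. In the \ER{} ensemble it is dominated by the size of $R/2$ generations of a branching process in which each variable has a binomial number of constraints with mean at most $d$. So $\E\,9^{N_v}$ is bounded uniformly in $n$ and $\Delta$, and $\E\sum_v\|p_v\|^2=O(n)$.

If $B_R(G,v)$ is a tree and $N_v\le\Delta$, then $p_v$ is the unit vector indexed by $\sigma^L_v$, and rounding returns $\sigma^L_v$. The fraction of other variables converges in probability to a number that tends to zero as $\Delta\to\infty$. By Cauchy--Schwarz, changing a fraction $\eta$ of the spins changes the value by at most $(\eta\,n^{-1}\sum_vd_v^2)^{1/2}$, and $n^{-1}\sum_vd_v^2$ converges in probability to a constant. For a large constant $\Delta$ the loss is therefore below $\eps/4$ with probability $1-o(1)$. Taking $D$ larger than $2^\Delta$ and than the constant in the second moment bound completes the proof.\qed

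\end{document}
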